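\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Allard-type boundary regularity up to density $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Allard's boundary regularity theorem, and Bourni's extension of it to $C^{1,\alpha}$ boundaries, require an area ratio close to $1/2$. We allow any area ratio below $3/2$, for integral $k$-varifolds with mean curvature in $L^p$, $p>k$, whose boundary mod $2$ is a $C^{1,\alpha}$ manifold. We prove boundary regularity, with uniform estimates, for orientable hypersurfaces of every dimension and for surfaces of every codimension. In arbitrary dimension and codimension we prove regularity outside a closed subset of the boundary of dimension at most $k-3$. Both $3/2$ and $k-3$ are optimal. No minimizing, stability or convexity assumption is made.
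\end{abstract}
\maketitle

\section{Introduction}

Allard's interior regularity theorem \cite{al1} of 1972 was followed in 1975 by a version at the boundary \cite{al2}. It concerns a $k$-varifold in the unit ball of $\R^{n+k}$ whose mean curvature is small in $L^p$, $p>k$, away from an almost flat $(k-1)$-dimensional manifold $\Gamma$ through the origin. If the area is at most $(1+\delta)/2$ times that of the unit $k$-ball, then near the origin the varifold is a $C^{1,\gamma}$ graph with boundary $\Gamma$. Allard's estimates depend on the $C^{1,1}$ norm of $\Gamma$, and Bourni \cite{bo} showed that $C^{1,\alpha}$ is enough. In both theorems $\delta$ is small and not explicit.

Our aim is to find how large the area can be. A plane containing $\Gamma$ has area ratio $1$, so to go past $1$ one has to require that $\Gamma$ really is the boundary. We assume that the varifold is integral and has boundary $\Gamma$ mod $2$. This holds for manifolds with boundary $\Gamma$ and for integer multiplicity currents with boundary $\Gamma$. For orientable hypersurfaces, and for $k=2$ in any codimension, we show that \emph{every $\delta<2$ is allowed}. Three half-planes show that $\delta=2$ is not. For general $k$ and $n$ and the same range of $\delta$, the singular boundary points form a set of dimension at most $k-3$, which is also optimal. The precise statement is Theorem~\ref{main}. For embedded orientable hypersurfaces we also classify the boundary tangent cones with no restriction on the area ratio: they consist of an odd number of half-planes (Theorem~\ref{books}).

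Earlier results beyond density $1/2$ mostly rest on a minimizing property; see the survey \cite{dl}. Hardt and Simon \cite{hs} proved complete boundary regularity for oriented area minimizing hypersurfaces. For hypersurfaces that minimize mod $2$, the bound $k-3$ is in \cite[Theorem 10.3]{wn}, and Guaraco and Parise \cite{gp} showed that it is attained. Minimizing currents with higher boundary multiplicity are treated in \cite{fl}, and soap films in \cite{dg}. Without minimality, a convex barrier can be used to classify tangent cones, as in \cite[Section 5]{al2} and, together with the mod $2$ condition, in \cite{wm}. For classical two-dimensional minimal surfaces, the density bound $3/2$ appears in the embeddedness theorem of Ekholm, White and Wienholtz \cite{eww}.

Most of the work, done in Section~\ref{cones}, is the classification of cones of density below $3/2$. We first show that the boundary force on such a cone has size at most $1$. The monotonicity argument of \cite{eww} then keeps all interior densities below $2$, and parity makes the interior singular set small. For hypersurfaces we next use an idea of Hardt and Simon \cite[Section 11]{hs}: on an orientable hypersurface, the angle around the boundary is single valued. In our setting this angle may be unbounded, and it need not pass to limits with multiplicity. We therefore bound the number of its branches, and test the first variation with a bounded increasing function of the angle that is adapted to these branches. In Section~\ref{regularity} a compactness argument reduces the main theorem to that of \cite{bo}, which we use and do not reprove.

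Two questions are left open. We do not know whether orientability gives full regularity below $3/2$ when $k\ge3$ and $n\ge2$. For hypersurfaces that need not be orientable and $k\ge3$, we prove that the threshold for full regularity is larger than $1$ and at most $1.211\ldots$, but we do not find its value.

\section{Notation and Preliminaries}\label{prelim}

Fix $n\ge1$, $k\ge2$, $p>k$ and $\alpha\in(0,1]$, and let $\gamma=\min\{\alpha,1-k/p\}$. Let $Y=\R^{k-1}\times\{0\}\subset\R^{n+k}$. We write $x=(y,z)\in Y\times Y^\perp$ and $r=|z|$. The volume of the unit ball of $\R^j$ is $\omega_j$. For a $k$-varifold $V$ with weight $\mu_V$ we set
\[
\Theta_V(x,t)=\frac{\mu_V(B_t(x))}{\omega_kt^k},\qquad \Theta_V(x)=\Theta_V(x,0)=\lim_{t\downarrow0}\Theta_V(x,t).
\]
The symbols $\nabla$, $\dvg$, $(\cdot)^\top$ and $(\cdot)^\perp$ refer to the tangent plane of the varifold over which we integrate. If $V$ is integral, $[V]$ is the flat chain obtained by reducing its multiplicity mod $2$; see \cite{wc}.

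\begin{definition}\label{adm}
A pair $(V,\Gamma)$ is \emph{$\eta$-admissible in $B_R(0)$} if the following hold.
\begin{itemize}
\item[(1)] $\Gamma$ is a closed $(k-1)$-dimensional $C^{1,\alpha}$ submanifold with $0\in\Gamma$ and $T_0\Gamma=Y$. The set $\Gamma\cap B_{4R}(0)$ is a graph $z=g(y)$, and any two of its points $b,b'$ satisfy
\[
|\proj_{N_b\Gamma}(b'-b)|\le\eta R^{-\alpha}|b'-b|^{1+\alpha},\qquad
\|\proj_{N_b\Gamma}-\proj_{N_{b'}\Gamma}\|\le\eta R^{-\alpha}|b'-b|^\alpha ,
\]
where $N_b\Gamma$ is the normal space.
\item[(2)] $V$ is an integral $k$-varifold of finite mass in $B_R(0)$. There is $H$ with $R^{1-k/p}\|H\|_{L^p(\mu_V)}\le\eta$ such that $\delta V(X)=-\int X\cdot H\,d\mu_V$ for all vector fields $X\in C^1_c(B_R(0))$ that vanish on $\Gamma$.
\item[(3)] $\partial[V]=[\Gamma]$ in $B_R(0)$.
\end{itemize}
\end{definition}

Apart from integrality and (3), this is the setting of \cite{bo}. By (3), $\Gamma\cap B_R(0)\subset\spt V$. We always take $\eta$ below a small constant depending on $n,k,p,\alpha$. If $b\in\Gamma$ and $0<t\le R-|b|$, then, up to a rigid motion, the pair is $\eta(t/R)^\gamma$-admissible in $B_t(b)$.

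Let $\reg V$ be the set of points of $\spt V\setminus\Gamma$ near which $V$ is a $C^1$ submanifold of \emph{multiplicity one}, and let $\sing V=\spt V\setminus(\Gamma\cup\reg V)$. If $V$ is the varifold of an integer multiplicity current with boundary $\Gamma$, then that current orients $\reg V$.

\begin{definition}\label{epsreg}
$V$ is \emph{$\e$-regular in $B_\rho(b)$}, where $b\in\Gamma$, if the following hold.
\begin{itemize}
\item[(i)] $\spt V$ has a unique tangent cone at $b$, which is one half, bounded by $T_b\Gamma$, of a $k$-plane $T$.
\item[(ii)] $M=\spt V\cap B_\rho(b)\setminus\Gamma$ is a $k$-dimensional $C^1$ submanifold whose closure contains $\Gamma\cap B_\rho(b)$, and $\proj_T$ is injective on $M$.
\item[(iii)] For all $x,x'\in M$,
\[
\|\proj_{T_xM}-\proj_T\|\le\e,\qquad \|\proj_{T_xM}-\proj_{T_{x'}M}\|\le\e\rho^{-\gamma}|x-x'|^\gamma .
\]
\end{itemize}
\end{definition}

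We use three results of \cite{bo}, numbered there as Theorem 3.1, Lemma 3.4 and Theorem 4.4.
\begin{itemize}
\item[(P1)] If $(W,Y)$ is $0$-admissible, then $\delta W(X)=0$ whenever $X$ is tangent to $Y$ along $Y$.
\item[(P2)] If $(V,\Gamma)$ is $\eta$-admissible in $B_1(0)$ and $b\in\Gamma\cap B_1(0)$, then
\[
t\mapsto e^{c\eta t^\alpha}\Theta_V(b,t)^{1/p}+c\eta t^{1-k/p}
\]
is nondecreasing on $(0,1-|b|]$, where $c=c(k,p,\alpha)$.
\item[(P3)] For each $\e\in(0,1)$ there is $\delta(\e)\in(0,1)$, depending also on $n,k,p,\alpha$, with this property. If $(V,\Gamma)$ is $\delta(\e)$-admissible in $B_R(0)$ and $\Theta_V(0,R)\le(1+\delta(\e))/2$, then $V$ is $\e$-regular in $B_{R/2}(0)$.
\end{itemize}
To obtain (P3) in this form, apply the cited theorem with parameter $1/2$, and once more with a small parameter to make the height excess small.

Let $\delta_0=\delta(1/2)$. If $\Theta_V(b)<(1+\delta_0)/2$, then (P3) applies in small balls about $b$, and integrality gives $\Theta_V(b)=1/2$. We call such points $b\in\Gamma$ \emph{regular}. The others form the relatively closed set
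\begin{equation}\label{S}
S(V)=\{b\in\Gamma:\Theta_V(b)>\tfrac12\}=\{b\in\Gamma:\Theta_V(b)\ge\tfrac{1+\delta_0}2\}.
\end{equation}

\begin{remark}\label{remove}
Let $Z$ be relatively closed in an open set $D$, with $\HH^{k-1}(Z)=0$. Suppose that $\mu_V(B_t(x))\le ct^k$, locally uniformly in $D$. If $V$ has generalized mean curvature $H\in L^1(\mu_V)$ in $D\setminus Z$, then the same holds in $D$. Indeed, cover a compact part of $Z$ by balls with $\sum t_j^{k-1}$ small. The associated cutoff function $\psi$ satisfies $\int|D\psi|\,d\mu_V\le c\sum t_j^{k-1}$.
\end{remark}

\begin{lemma}[compactness]\label{compact}
Let $(V_i,\Gamma_i)$ be $\eta_i$-admissible in $B_{R_i}(0)$, with $\eta_i\to0$ and $\Theta_{V_i}(0,R_i)\le m<\infty$. Assume that either $R_i\equiv R$ or $R_i\to R=\infty$. Then a subsequence converges in $B_R(0)$ to a varifold $W$. The pair $(W,Y)$ is $0$-admissible in $B_t(0)$, with $\Theta_W(0,t)\le m$, for every finite $t\le R$. Along this subsequence:
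\begin{itemize}
\item[(i)] if $b_i\in\Gamma_i$, $b_i\to y\in B_R(0)$ and $0\le t_i\to0$, then $\limsup\Theta_{V_i}(b_i,t_i)\le\Theta_W(y)$;
\item[(ii)] if each $\reg V_i$ is orientable, so is $\reg W$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\Gamma_i\to Y$ locally in $C^1$. By (P2), the area ratios at points of $\Gamma_i$ are locally uniformly bounded. So a subsequence converges to some $W$ with $\Theta_W(0,t)\le m$ and with locally bounded area ratios along $Y$. In particular $\mu_W(Y)=0$. By Allard's compactness theorem \cite[6.4]{al1}, $W$ is integral and stationary off $Y$.

Let $X$ be a compactly supported Lipschitz field that vanishes on $Y$ and is $C^1$ off $Y$. Cutting it off in $\{r<h\}$ changes $\int\dvg X\,d\mu_W$ by at most $c\mu_W(\spt X\cap\{r<h\})$, which tends to $0$ with $h$. Hence
\begin{equation}\label{lip}
\int\dvg X\,d\mu_W=0 .
\end{equation}

By compactness for flat chains, we may assume that $[V_i]\to A$, where $\partial A=[Y]$ and the mass measure of $A$ is at most $\mu_W$. White's theorem \cite[Theorem 3.3]{wc} states that if integral varifolds converge with locally bounded first variation, and their mod $2$ boundaries converge, then their chains converge to the chain of the limit. Applied off $Y$, it gives $A=[W]$ there. Since $\mu_W(Y)=0$, we get $A=[W]$ everywhere. Thus $(W,Y)$ is $0$-admissible.

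By (P2), the upper limit in (i) is at most $\omega_k^{-1}t^{-k}\mu_W(\overline B_t(y))$ for every small $t>0$. This proves (i). By Allard's interior theorem, any relatively compact open subset of $\reg W$ is diffeomorphic, for large $i$, to an open subset of $\reg V_i$ that is a graph over it. This proves (ii).
\end{proof}

A \emph{spanning cone} is a dilation invariant varifold $C$ such that $(C,Y)$ is $0$-admissible in every ball about $0$. We write $\Theta(C)=\Theta_C(0)$. By (P2), $\Theta_C(y,t)\le\Theta(C)$ for all $y\in Y$ and $t\ge0$. Together with interior monotonicity, this bounds all area ratios of $C$.

By Lemma~\ref{compact}, blow-ups of an admissible pair at $b\in\Gamma$ subconverge, after a rotation, to varifolds with constant area ratio $\Theta_V(b)$ at $0$. These are spanning cones. Indeed, the usual proof of dilation invariance \cite[\S\S17, 19]{si} tests only with radial fields, which (P1) allows.

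The \emph{spine} of $C$ is the largest subspace of $Y$ along which $C$ is translation invariant. If the spine is $Y$, then $C$ is the product of $Y$ with a one-dimensional integral cone. It is then an \emph{open book}, that is, a sum of finitely many half-planes bounded by $Y$, not necessarily distinct. Their number is $2\Theta(C)$, and it is odd because $\partial[C]=[Y]$. Therefore
\begin{equation}\label{parity}
\text{a spanning open book with }\Theta(C)<\tfrac32\text{ is a single half-plane.}
\end{equation}

\begin{lemma}\label{cover}
Let $(W,Y)$ be $0$-admissible in $B_R(0)$. Let $P(y,z)=(y,|z|)$, and let $D^+$ be the open upper half of the ball of radius $R$ in $\R^k$. Then $P(\spt W)\supset D^+$, and $\mu_W(P^{-1}(A))\ge\HH^k(A)$ for every Borel set $A\subset D^+$.
\end{lemma}

\begin{proof}
The map $P$ is $1$-Lipschitz and preserves $|x|$. So $P_\#[W]$ is a top-dimensional chain in the $k$-ball, supported in the closed upper half and with boundary $[Y]$. It must be $[D^+]$. The first claim follows because $P$ is proper, and the second follows from the area formula.
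\end{proof}

The next lemma is Federer's dimension reduction (cf.\ \cite[Appendix A]{si}).

\begin{lemma}\label{reduce}
Let $j\ge0$. Suppose that every spanning cone with density below $3/2$ and spine of dimension greater than $j$ is a half-plane. Then, for every admissible pair, $S(V)\cap\{\Theta_V<3/2\}$ has Hausdorff dimension at most $j$.
\end{lemma}

\begin{proof}
Suppose that this set has positive $\HH^d$ measure for some $d>j$. At one of its points it has positive upper density with respect to the content $\HH^d_\infty$. Blow up there along radii that realize this density, to get a spanning cone $C$ with $\Theta(C)<3/2$. By \eqref{S} and Lemma~\ref{compact}(i), limits of singular boundary points are singular. Hence $\HH^d(S(C))>0$.

If the spine of $C$ has dimension at most $j$, it is $\HH^d$-null, and we repeat the argument at a point of $S(C)$ outside it. The new cone has a larger spine. After finitely many steps we reach a half-plane with a singular boundary point, which is absurd.
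\end{proof}

\section{First Variation and Tangent Cones}\label{cones}

We start with a monotonicity identity at interior points, in the spirit of \cite{eww}.

\begin{lemma}\label{identity}
Let $C$ be a spanning cone with $\Theta(C)<3/2$. There is a continuous map $U:Y\times(0,\infty)\to Y^\perp$ with $|U|\le1$ such that, for every $x_0=(y_0,z_0)\notin Y$,
\begin{equation}\label{mono}
\Theta_C(x_0)+\frac1{\omega_k}\int\frac{|x_0^\perp|^2}{|x-x_0|^{k+2}}\,d\mu_C(x)
=\Theta(C)+\frac{z_0\cdot U(y_0,|z_0|)}{2|z_0|}.
\end{equation}
In particular, $\Theta_C(x_0)<2$.
\end{lemma}

\begin{proof}
By \eqref{parity}, Lemma~\ref{reduce} applies with $j=k-2$. So $\Theta_C=1/2$ at $\HH^{k-1}$-almost every point of $Y$.

Define $\psi$ on $[0,\infty)$ by $\psi(0)=1$ and
\[
\psi'(t)=-\frac{2\omega_{k-1}}{\omega_k}(1-t^2)_+^{(k-1)/2}.
\]
Then $\psi=0$ on $[1,\infty)$. Let $X\in C^1_c$. Applying \eqref{lip} to $(1-\psi(r/h))X$ gives
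\[
\delta C(X)=\int\psi(r/h)\dvg X\,d\mu_C+\frac1h\int\psi'(r/h)\,\nabla r\cdot X\,d\mu_C .
\]
The first term tends to $0$ with $h$. We have $\HH^{k-1}(Y\cap B_h(x))=\omega_{k-1}(h^2-r^2)_+^{(k-1)/2}$. So by Fubini's theorem the absolute value of the second term is at most
\[
\int_Y\frac{2}{\omega_kh^k}\int_{B_h(y)}|X|\,d\mu_C\,dy .
\]
By dominated convergence this tends to $\int_Y2\Theta_C|X|\,dy=\int_Y|X|\,dy$. Together with (P1), this shows that
\[
\delta C(X)=-\int_Y\nu\cdot X\,dy\qquad\text{for some }\nu:Y\to Y^\perp\text{ with }|\nu|\le1 .
\]

Let $0<t<|z_0|<R$. After the usual smoothing, we insert
\[
X=\big(\max\{|x-x_0|,t\}^{-k}-R^{-k}\big)_+(x-x_0).
\]
Since $x^\perp=0$ on a cone, we obtain
\begin{multline*}
\Theta_C(x_0,t)-\Theta_C(x_0,R)+\frac1{\omega_k}\int_{B_R(x_0)\setminus B_t(x_0)}\frac{|x_0^\perp|^2}{|x-x_0|^{k+2}}\,d\mu_C\\
=\frac1{k\omega_k}\int_Y\big(|y-x_0|^{-k}-R^{-k}\big)_+\,\nu\cdot z_0\,dy .
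\end{multline*}
Letting $t\to0$ and $R\to\infty$ gives \eqref{mono}, with
\[
U(y_0,\tau)=\frac{2\tau}{k\omega_k}\int_Y\frac{\nu(y)\,dy}{(|y-y_0|^2+\tau^2)^{k/2}} .
\]
This is the Poisson integral of $\nu$. So it is continuous and $|U|\le1$.
\end{proof}

\begin{corollary}\label{low}
Let $C$ be a spanning cone with $\Theta(C)<3/2$.
\begin{itemize}
\item[(1)] $\sing C$ has dimension at most $k-2$.
\item[(2)] If the spine of $C$ has dimension at least $k-2$, then $C$ is a half-plane. This is always the case when $k=2$.
\end{itemize}
\end{corollary}

\begin{proof}
A tangent cone at a point $x_0\in\spt C\setminus Y$ is stationary and integral. It has no boundary mod $2$, by White's theorem, and its density is below $2$, by Lemma~\ref{identity}. Suppose that it is invariant along a $(k-1)$-dimensional subspace. Then it consists of an even number of half-planes, and of fewer than four. So there are two, and by stationarity they form a plane of multiplicity one. Allard's interior theorem then gives $x_0\in\reg C$. Statement (1) now follows from the stratification of points by their tangent cones \cite{ws}.

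For (2), write $C=\R^{k-2}\times C'$, where $C'$ is a two-dimensional cone bounded by a line. Every tangent cone of $C$ off $Y$ is invariant along $\R^{k-2}$ and along the radial direction. Hence $\sing C=\emptyset$, by the previous paragraph. Away from the two poles on the boundary line, the link of $C'$ is therefore a properly embedded union of geodesics of multiplicity one. Its components are meridians, of length $\pi$, and great circles, of length $2\pi$. The number of meridians is odd, and the total length is $2\pi\Theta(C)<3\pi$. So the link is a single meridian.
\end{proof}

\begin{corollary}\label{dimension}
For every admissible pair, $S(V)\cap\{\Theta_V<3/2\}$ is empty if $k=2$, and has dimension at most $k-3$ if $k\ge3$. If $k=3$, its points are isolated in $S(V)$.
\end{corollary}

\begin{proof}
The first sentence follows from Corollary~\ref{low}(2) and Lemma~\ref{reduce}. Let $k=3$, and suppose that points $b_i\in S(V)\setminus\{b\}$ converge to a point $b$ with $\Theta_V(b)<3/2$. Blowing up at the scales $|b_i-b|$ gives a cone $C$ with $\Theta(C)<3/2$ such that $S(C)$ contains a ray. This contradicts the dimension bound for $C$.
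\end{proof}

\subsection*{Hypersurfaces}
For the rest of this section $n=1$, and we identify $Y^\perp$ with $\mathbb C$. We call an admissible pair \emph{unlinked} if $z-g(y)$ has a continuous real valued argument on $\reg V$. Equivalently, every loop in $\reg V$ has linking number $0$ with $\Gamma$. The following observation goes back to \cite{hs}.

\begin{lemma}\label{link}
If $\reg V$ is orientable and $\HH^{k-1}(\sing V)=0$, then $(V,\Gamma)$ is unlinked.
\end{lemma}

\begin{proof}
Orient $\reg V$, and let $T$ be the resulting rectifiable current in $B_R(0)$. Then $\partial T$ is a locally flat $(k-1)$-chain supported in $\Gamma\cup\sing V$. A flat $(k-1)$-chain with $\HH^{k-1}$-null support vanishes \cite[4.1.20]{fe}, so $\partial T$ is supported in $\Gamma$. Since $\Gamma\cap B_R(0)$ is connected, the constancy theorem \cite[4.1.31]{fe} gives $\partial T=Q[\![\Gamma]\!]$ for a constant $Q$. We have $Q\ne0$, because $T$ reduces mod $2$ to $[V]$ and $\partial[V]\ne0$.

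Let $c$ be a loop in $\reg V$. Pushing it slightly along the unit normal gives a loop $c'$ that misses $\spt V$ and is homotopic to $c$ in $B_R(0)\setminus\Gamma$. The intersection number of $c'$ with $T$ is $0$. Up to sign, it is also $Q$ times the linking number of $c'$ with $\Gamma$.
\end{proof}

The main step needs no restriction on the size of the density.

\begin{lemma}\label{angle}
In the situation of Lemma~\ref{compact}, suppose that $R_i\to\infty$ and that the limit is a cone $C$. If each $(V_i,\Gamma_i)$ is unlinked and $\HH^{k-1}(\sing V_i)=0$, then $C$ is an open book.
\end{lemma}

\begin{proof}
Let $Z(y,z)=(0,\sqrt{-1}\,z)$ be the field that generates rotations about $Y$. Its divergence vanishes on every plane. Any local branch of $\arg z$ has gradient $Z/r^2$. We fix an open set $K\Subset\R^{k+1}\setminus Y$ and show that $Z^\top=0$ at $\mu_C$-almost every point of $K$.

Cover $K$ by finitely many balls $B_t(x_l)$ such that $\overline B_{2t}(x_l)$ misses $Y$. Set
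\[
\zeta(x)=\beta(|x|)\,\psi(r/h),
\]
where $\beta$ and $\psi$ are smooth functions with values in $[0,1]$, chosen as follows. The function $\beta$ has compact support, and $\beta(|x|)=1$ on $K$. The function $\psi$ equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. We take $h$ so small that $\zeta=1$ on $K$.

Let $\Omega\Subset\R^{k+1}\setminus Y$ be an open set containing $\spt\zeta$ and all the $\overline B_{2t}(x_l)$. For large $i$, the function $g_i$ that describes $\Gamma_i$ satisfies $|g_i(y)|<|z|/2$ on $\Omega$. Since $(V_i,\Gamma_i)$ is unlinked, $z$ then has a continuous argument
\[
\phi_i:\reg V_i\cap\Omega\to\R .
\]

\emph{Step 1: the branches of $\phi_i$.} Let $D\subset\Omega$ be a ball, and let $\phi_D$ be a smooth branch of $\arg z$ on $D$. The sets
\[
M_j=\{x\in\reg V_i\cap D:\phi_i(x)=\phi_D(x)+2\pi j\},\qquad j\in\mathbb Z,
\]
are open and closed in $\reg V_i\cap D$. So the restriction of $V_i$ to $M_j$ has generalized mean curvature $H_i$ in $D\setminus\sing V_i$. By interior monotonicity for $V_i$ and Remark~\ref{remove}, the same holds in all of $D$.

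Take $D=B_{2t}(x_l)$, and recall that $\|H_i\|_{L^p}\to0$. By the interior monotonicity formula, for large $i$ each $M_j$ that meets $B_t(x_l)$ has area at least $\omega_kt^k/2$. On the other hand, $\mu_{V_i}(D)\le\mu_C(\overline D)+1$ for large $i$. So the number of such $j$ is bounded independently of $i$ and $h$.

It follows that $\phi_i(\reg V_i\cap K)$ is covered by a bounded number of intervals of length $\pi$. We can therefore choose smooth nondecreasing functions $\chi_i:\R\to[0,A]$, with bounded derivative, such that
\[
\chi_i'(\phi_i)\ge1\quad\text{on }\reg V_i\cap K .
\]
Here $A$ depends on neither $i$ nor $h$.

\emph{Step 2: the first variation.} The first variation formula for $V_i$ holds for the field $\chi_i(\phi_i)\zeta Z$. Indeed, by a partition of unity it suffices to work in a ball $D\subset\Omega$. On each $M_j$ the field is the restriction of a smooth ambient field, so we may use Step 1 and sum over $j$. This gives
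\[
\int\chi_i'(\phi_i)\,\zeta\,\frac{|Z^\top|^2}{r^2}\,d\mu_{V_i}
=-\int\chi_i(\phi_i)\,\big(\nabla\zeta\cdot Z+\zeta\,Z\cdot H_i\big)\,d\mu_{V_i}.
\]
We use the bounds on $\chi_i$ and $\chi_i'$, and let $i\to\infty$ with $h$ fixed. Varifold convergence yields
\[
\int_K\frac{|Z^\top|^2}{r^2}\,d\mu_C\le A\int|\nabla\zeta\cdot Z|\,d\mu_C .
\]
On the cone $C$ we have $\nabla|x|=x/|x|$, which is orthogonal to $Z$. Since $|Z|=r$, the right side is at most
\[
2A\sup|\psi'|\int_{\{h\le r\le2h\}}\beta(|x|)\,d\mu_C ,
\]
and this tends to $0$ with $h$.

Since $K$ was arbitrary, $Z^\top=0$ almost everywhere. As $C$ has codimension one, $T_xC$ is then the orthogonal complement of $Z(x)$, which contains $Y$. For $v\in Y$ and $f\in C^1_c$, (P1) now gives $\int v\cdot Df\,d\mu_C=\delta C(fv)=0$. Hence the spine of $C$ is $Y$.
\end{proof}

\begin{corollary}\label{oriented}
If $n=1$ and $C$ is a spanning cone with $\Theta(C)<3/2$ and $\reg C$ orientable, then $C$ is a half-plane.
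\end{corollary}

\begin{proof}
By Corollary~\ref{low}(1) and Lemma~\ref{link}, Lemma~\ref{angle} applies to the constant sequence $C$. Now use \eqref{parity}.
\end{proof}

Without orientability one can still go beyond density $1$. Let $m_k\le3/2$ be the infimum of the densities of the spanning cones in $\R^{k+1}$ other than half-planes. For cones over branched minimal surfaces in $\mathbb S^3$, the lower bound $1$ appears in \cite{bk}.

\begin{lemma}\label{mk}
$m_k>1$.
\end{lemma}

\begin{proof}
It suffices to show that a spanning cone $C$ with $\Theta(C)\le1$ is a half-plane. Indeed, this gives $m_k\ge1$, and if $m_k=1$ then Lemma~\ref{compact} produces a spanning cone of density exactly $1$. By \eqref{parity}, we need only show that $C$ is an open book.

Suppose first that $z\cdot U(y,|z|)>0$ on $\spt C\setminus Y$. By Lemma~\ref{cover}, $U$ then vanishes nowhere, so it has a continuous argument on the half-space $Y\times(0,\infty)$. On $\reg C$ the vector $z$ makes an acute angle with $U$, so it too has a continuous argument. By Corollary~\ref{low}(1) and Lemma~\ref{angle}, $C$ is an open book.

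Otherwise the right side of \eqref{mono} is at most $1$ for some $x_0\in\spt C\setminus Y$. Since $\Theta_C(x_0)\ge1$, we get $x_0\in T_xC$ for almost every $x$. Let $\Pi$ be the hyperplane $Y+\R x_0$, and let $C'$ be the restriction of $C$ to the complement of $\Pi$. Testing stationarity with multiples of the constant field $x_0$ shows that $C'$ is invariant under translation along $x_0$.

If $y\in Y\cap\spt C'$, then $\spt C$ contains the whole line $y+\R x_0$. This is impossible if $y$ is regular. So $\spt C'\cap\Pi\subset S(C)+\R x_0$, which is $\HH^{k-1}$-null by Corollary~\ref{dimension}. By Remark~\ref{remove}, $C'$ is a stationary integral cone in $\R^{k+1}$.

If $C'\ne0$, its density is at least $1$, and so $C'=C$. This is impossible, because $\spt C'$ misses the regular points of $Y$. Thus $C$ is supported in $\Pi$, and it is an open book by the constancy theorem.
\end{proof}

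\section{Boundary Regularity Theorem}\label{regularity}

We can now state the main result. Recall that $\e$-regularity (Definition~\ref{epsreg}) includes $C^{1,\gamma}$ estimates up to the boundary, with $\gamma=\min\{\alpha,1-k/p\}$.

\begin{theorem}\label{main}
Let $\frac12\le m<\frac32$, $0<s<1-(m-\frac12)^{1/k}$ and $\e\in(0,1)$. There exist $\eta,\rho>0$, depending only on $n,k,p,\alpha,m,s$ and $\e$, with the following property. Suppose that $(V,\Gamma)$ is $\eta$-admissible in $B_1(0)$ and that
\[
\omega_k^{-1}\mu_V(B_1(0))\le m .
\]
\begin{itemize}
\item[(i)] The compact set $S(V)\cap\overline B_s(0)$ is empty if $k=2$, finite if $k=3$, and of Hausdorff dimension at most $k-3$ if $k\ge4$.
\item[(ii)] Assume in addition one of the following:
\begin{itemize}
\item[(a)] $k=2$;
\item[(b)] $n=1$ and $\reg V$ is orientable;
\item[(c)] $n=1$ and $m<m_k$, where $m_k>1$ is as in Lemma~\ref{mk}.
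\end{itemize}
Then $V$ is $\e$-regular in $B_\rho(b)$ for every $b\in\Gamma\cap\overline B_s(0)$.
\end{itemize}
\end{theorem}

\begin{proof}
Both parts are proved by contradiction, using the following construction. Let $(V_i,\Gamma_i)$ satisfy the hypotheses with $\eta_i\to0$, and let $b_i\in\Gamma_i\cap\overline B_s(0)$. Pass to a subsequence such that $V_i\to W$, as in Lemma~\ref{compact}, and $b_i\to y\in Y\cap\overline B_s(0)$.

The set $B_1(0)\setminus B_{1-s}(y)$ is a union of fibres of $P$. By Lemma~\ref{cover}, its $\mu_W$ measure is at least $\frac12\omega_k(1-(1-s)^k)$. Hence
\begin{equation}\label{below}
\Theta_W(y)\le\Theta_W(y,1-s)\le\frac12+\frac{m-\frac12}{(1-s)^k}<\frac32 .
\end{equation}

By Lemma~\ref{compact}(i), $\Theta_{V_i}(b_i)<3/2$ for large $i$. Since the sequence was arbitrary, $\Theta_V<3/2$ on $\Gamma\cap\overline B_s(0)$ whenever $\eta$ is small enough. Statement (i) now follows from Corollary~\ref{dimension}.

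For (ii), by (P3) it is enough to find $\eta\le\delta(\e)$ and $\rho\le(1-s)/2$ such that
\[
\Theta_V(b,2\rho)\le\frac{1+\delta(\e)}2\qquad\text{for all }b\in\Gamma\cap\overline B_s(0).
\]
If there are none, we obtain sequences as above, all satisfying the same one of (a), (b) and (c), and radii $\rho_i\to0$ with $\Theta_{V_i}(b_i,2\rho_i)>(1+\delta(\e))/2$. By Lemma~\ref{compact}(i) and \eqref{below}, any tangent cone $C$ of $W$ at $y$ satisfies
\[
\tfrac12<\Theta(C)<\tfrac32 .
\]
In case (a) this contradicts Corollary~\ref{low}(2). In case (b), two applications of Lemma~\ref{compact}(ii) show that $\reg C$ is orientable, and we contradict Corollary~\ref{oriented}.

In case (c) the range of $s$ is to be adapted to the smaller threshold: \emph{the assertion in case \textup{(c)} is made only for those $s$ that also satisfy}
\begin{equation}\label{range}
s<1-\Big(\frac{m-\frac12}{m_k-\frac12}\Big)^{1/k}.
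\end{equation}
The right side is positive because $m<m_k$. For such $s$, the estimate \eqref{below} gives $\frac12<\Theta(C)<m_k$, which contradicts the definition of $m_k$.
\end{proof}

For embedded orientable hypersurfaces, the gap between $1/2$ and $3/2$ is the first in an infinite sequence of gaps.

\begin{theorem}\label{books}
Let $n=1$, and let $(V,\Gamma)$ be admissible in $B_1(0)$, with $\reg V$ orientable and $\HH^{k-1}(\sing V)=0$. Then every tangent cone of $V$ at a point $b\in\Gamma\cap B_1(0)$ is a sum of an odd number of half-planes bounded by $T_b\Gamma$. In particular $\Theta_V(b)\in\{\frac12,\frac32,\frac52,\dots\}$.
\end{theorem}

\begin{proof}
Let the tangent cone arise from the scales $\lambda_i\to0$, and put $t_i=\sqrt{\lambda_i}$. Restrict $V$ to $B_{t_i}(b)$, move $b$ to $0$ and $T_b\Gamma$ to $Y$, and dilate by $1/\lambda_i$. The resulting pairs satisfy the hypotheses of Lemma~\ref{compact}, with $R_i=t_i/\lambda_i\to\infty$ and $\eta_i=\eta t_i^\gamma\to0$. They are unlinked by Lemma~\ref{link}. So Lemma~\ref{angle} applies, and the number of half-planes is odd because the limit is a spanning cone.
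\end{proof}

\begin{remark}[sharpness]
All the following examples are $0$-admissible with $\Gamma=Y$. They lie in $\R^{k+1}$, and hence occur in every codimension.

(1) Three distinct half-planes bounded by $Y$ have area ratio $3/2$. They are embedded and orientable off $Y$, and every point of $Y$ is singular. So $3/2$ cannot be reached in (i), (ii)(a) or (ii)(b) of Theorem~\ref{main}.

(2) Consider the Lawson M\"obius band
\[
\{(e^{\sqrt{-1}\,t}\sin u,\ e^{2\sqrt{-1}\,t}\cos u):0\le u\le\tfrac\pi2,\ t\in\R\}\subset\mathbb S^3 .
\]
It is embedded, minimal and bounded by a great circle; see \cite{gp}. The cone over it has density
\[
\frac12\int_0^{\pi/2}\sqrt{1+3\cos^2u}\,du=1.211\ldots
\]
Its product with $\R^{k-3}$ is a spanning cone whose singular boundary set is $\R^{k-3}$. So for $k\ge3$ the dimension $k-3$ is attained, orientability cannot be dropped from (ii)(b) or from Theorem~\ref{books}, and $m_k\le1.211\ldots$

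(3) Add to a half-plane a hyperplane orthogonal to a vector of $Y$, at distance $d<1$ from the origin. The area ratio in $B_1(0)$ is $\frac12+(1-d^2)^{k/2}$, and there is a singular boundary point at distance $d$ from the origin. So $s$ must tend to $0$ as $m\to3/2$, although we do not claim that our range of $s$ is optimal. The case $d=0$ shows that the hypothesis on $\sing V$ in Theorem~\ref{books} is needed.
\end{remark}

\begin{thebibliography}{99}
\bibitem{al1} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) 95 (1972), 417--491.
\bibitem{al2} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. (2) 101 (1975), 418--446.
\bibitem{bk} J. Bernstein and D. Ketover, \emph{On the Willmore energy of M\"obius bands}, arXiv:2609.26745.
\bibitem{bo} T. Bourni, \emph{Allard-type boundary regularity for $C^{1,\alpha}$ boundaries}, Adv. Calc. Var. 9 (2016), 143--161. Numbering as in arXiv:1008.4728.
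\bibitem{dl} C. De Lellis, \emph{The regularity theory for the area functional (in geometric measure theory)}, arXiv:2110.11324.
\bibitem{dg} C. De Lellis and F. Glaudo, \emph{Boundary Plateau laws I}, arXiv:2610.37559.
\bibitem{eww} T. Ekholm, B. White and D. Wienholtz, \emph{Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math. (2) 155 (2002), 209--234.
\bibitem{fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{fl} I. Fleschler, \emph{Allard-type regularity theory for area minimizing currents at boundaries with arbitrary multiplicity}, arXiv:2409.00820.
\bibitem{gp} M. A. M. Guaraco and D. Parise, \emph{White's cone over the M\"obius band is area-minimising}, arXiv:2609.24909.
\bibitem{hs} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. (2) 110 (1979), 439--486.
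\bibitem{si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.
\bibitem{ws} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.
\bibitem{wc} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009), 41--62.
\bibitem{wn} B. White, \emph{Topics in geometric measure theory}, lecture notes by O. Chodosh, Stanford University.
\bibitem{wm} B. White, \emph{Mean curvature flow with boundary}, Ars Inven. Anal. (2021).
\end{thebibliography}

\end{document}
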